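\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{corollary}{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}

\title[On computability of large $N$ limits]{On computability of large $N$ limits in lattice Yang--Mills theory and matrix models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
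We prove that the large $N$ limit of $U(N)$ lattice Yang--Mills theory, with the Wilson action on finite regions of $\Z^4$, is not computable. No algorithm approximates its free energy to within any fixed error, and none approximates its Wilson loop expectations to within $1/250$. The proof uses the theorem LIN-MIP$^*$=RE to make the entropy of almost flat connections depend on whether a Turing machine halts. From MIP$^*$=RE alone, we obtain the same conclusion for the free energy and the quantum ground state energy of two Hermitian matrices with a polynomial potential. It follows that the large $N$ bootstrap does not converge in general, whatever effective family of valid constraints is added to it.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of 't~Hooft \cite{tHooft}, a guiding hope in the study of gauge theories and matrix integrals has been that they become solvable when the size $N$ of the matrices tends to infinity. This hope has been realized for a single matrix \cite{BIPZ}, for lattice gauge theory in two dimensions \cite{GW}, for small perturbations of Gaussian or Haar measure \cite{GMS,CGM}, for convex potentials \cite{GS}, and for lattice gauge theory at strong coupling \cite{Chatterjee}. Beyond special cases of this kind, a basic problem has remained open: can the large $N$ limit be calculated at arbitrary coupling, even numerically?

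There is a natural candidate for a general method. The limiting moments satisfy the loop equations \cite{MM} and form positive semidefinite matrices, and any finite part of these constraints gives rigorous bounds. This method, known as the \emph{bootstrap}, was proposed for lattice gauge theory by Anderson and Kruczenski \cite{AK}, for matrix integrals by Lin \cite{Lin}, and for matrix quantum mechanics by Han, Hartnoll and Kruthoff \cite{HHK}. It was developed further by Kazakov and Zheng \cite{KZ1,KZ2}. The bounds are often very accurate, which raises the question of whether some version of the method always converges to the true answer.

We answer both questions in the negative. In order not to assume that the limits exist, we use a generous notion of approximation. Suppose that each input determines a real sequence $(a_N)$. We say that an algorithm \emph{approximates the large $N$ limit of $a_N$ to within $\epsilon$} if, on every input, it returns a rational number $q$ with
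$$\liminf_N a_N-\epsilon\leq q\leq\limsup_N a_N+\epsilon.$$

Our main result concerns gauge theory. Let $\Lambda$ be a finite subset of $\Z^4$. Its \emph{edges} and \emph{plaquettes} are the unit segments and unit squares all of whose vertices lie in $\Lambda$. A configuration assigns an element of $U(N)$ to each oriented edge, with reversal of the edge corresponding to inversion. We write $U_\ell$ for the product along a closed path $\ell$, and $\tr$ for the normalized trace. For $\beta>0$, the \emph{Wilson measure} is the probability measure
$$\frac1{Z_N}\exp\Big(-2\beta N^2\sum_{\text{plaquettes }p}(1-\re\tr U_p)\Big)\,dU,$$
where $dU$ is the product of the Haar probability measures. The \emph{free energy} is $F_N(\Lambda,\beta):=N^{-2}\log Z_N$, and the \emph{Wilson loop expectation} $W_N(\Lambda,\beta,\ell)$ is the mean of $\re\tr U_\ell$.

\begin{theorem}
Fix any $K>0$. No algorithm, given a finite connected $\Lambda\subseteq\Z^4$ and an integer $\beta\geq1$, approximates the large $N$ limit of $F_N(\Lambda,\beta)$ to within $K$. No algorithm, given also a loop $\ell$ in $\Lambda$, approximates the large $N$ limit of $W_N(\Lambda,\beta,\ell)$ to within $1/250$.
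\end{theorem}

The closest earlier result is a zero temperature statement. As Goldbring and Hart showed \cite{GH}, MIP$^*$=RE \cite{MIP} implies that the infimum of a trace expression over contractions of all sizes cannot be approximated by an algorithm. This gives no information about the Wilson action, which is always minimized by the trivial configuration. The dependence on a Turing machine must therefore come from entropy.

To produce it, we start from the recent theorem LIN-MIP$^*$=RE \cite{LIN1,LIN2}. This supplies a finitely presented group with a central involution $J$ that can be far from $1$ in an accurate approximate representation exactly when a given machine halts. We attach many copies of the symmetric group $S_3$ along $J$. These contribute many parameters when $J$ has trace close to $0$, and few when $J$ is close to $1$. We then realize the resulting group as the fundamental group of a region in $\Z^4$. At a computable value of $\beta$, the count of parameters decides the behavior of the Wilson measure.

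The idea that fundamental groups can make a four-dimensional theory uncomputable goes back at least to Geroch and Hartle \cite{GHa}. Undecidability of the word problem does not suffice for our purpose, since at a given $\beta$ the plaquette relations hold only approximately and errors accumulate along a long derivation. We need the computable gap that comes from nonlocal games. We also stress that the region is part of the input. The theorem says nothing about the infinite volume theory on all of $\Z^4$.

Our second result concerns Hermitian matrices. The definitions are given in Section~4.

\begin{theorem}
Fix any $K>0$. No algorithm, given a confining polynomial potential in two Hermitian matrices, approximates the large $N$ limit of the free energy to within $K$. The same holds for the ground state energy of the associated matrix quantum mechanics.
\end{theorem}

This theorem uses only MIP$^*$=RE, and its proof is much closer to the zero temperature argument. The two theorems have the following consequence, made precise in Section~5.

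\begin{corollary}
Every effective hierarchy of valid lower bounds for large $N$ Wilson loop expectations fails to converge to the true value on some input. The same holds for the ground state energy of two-matrix quantum mechanics.
\end{corollary}

We also show that extrapolation from finite $N$ cannot be justified in general, because the large $N$ behavior need not set in before any computable value of $N$. The results that we use from quantum complexity theory are stated in the next section, and no knowledge of their proofs is required.

\section{Preliminaries}

\subsection{Norms and volumes}

For $x\in M_N(\C)$, we write $\|x\|$ for the operator norm and set $\|x\|_2:=\tr(x^*x)^{1/2}$. For a unitary $u$, we have $\|u-1\|_2^2=2-2\re\tr u$. On tuples we use the metric $\dist(u,u'):=\max_s\|u_s-u'_s\|_2$. We adopt the convention $\sgn(0)=1$.

Our constructions take a Turing machine $T$ as input. The letter $C$ denotes a number, at least $1$, that can be computed from $T$ and may change from one occurrence to the next. It never depends on the size of the matrices, or on the parameters $\epsilon$, $\eta$ and $\beta$ below.

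The following is a standard form of Szarek's covering estimates \cite{Szarek}.

\begin{fact}\label{volume}
There is a universal constant $c\geq1$ such that, for all $N$ and $0<\epsilon\leq1$, an open or closed $\|\cdot\|_2$-ball of radius $\epsilon$ in $U(N)$ has Haar measure between $(\epsilon/c)^{N^2}$ and $(c\epsilon)^{N^2}$.
\end{fact}

The upper bound is trivially true for $\epsilon>1$ as well. By considering a maximal $\epsilon$-separated set, we see that $U(N)$ contains an $\epsilon$-separated set with at least $(c\epsilon)^{-N^2}$ elements. For $\epsilon\leq 1$, it is covered by at most $(2c/\epsilon)^{N^2}$ balls of radius $\epsilon$.

\subsection{Presentations}

Let $\cP=\langle S\mid R\rangle$ be a finite presentation. Its \textbf{energy} is the function
$$H_\cP(u):=\sum_{w\in R}\|w(u)-1\|_2^2,\qquad u\in U(N)^S.$$
The zeros of $H_\cP$ are the $N$-dimensional unitary representations of the group. The next lemma is the mechanism behind the invariance of free entropy dimension under changes of generators; compare \cite{Voiculescu,Jung}.

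\begin{lemma}\label{change}
Given finite presentations $\cP=\langle S\mid R\rangle$ and $\cQ=\langle S'\mid R'\rangle$ of isomorphic groups, one can compute a number $C$ and tuples of words with the following properties. For every $N$, the words define $C$-Lipschitz maps
$$\Phi:U(N)^{S'}\to U(N)^S\quad\text{and}\quad\Psi:U(N)^S\to U(N)^{S'}$$
such that
$$H_\cP(\Phi u)\leq CH_\cQ(u)\quad\text{and}\quad \dist(\Psi\Phi u,u)^2\leq CH_\cQ(u).$$
The same inequalities hold with $\cP,\Phi$ and $\cQ,\Psi$ interchanged.
\end{lemma}

\begin{proof}
Two tuples of words define mutually inverse isomorphisms precisely when certain finitely many words are products of conjugates of relators and their inverses. We search simultaneously for the tuples and for these identities in the free groups. The search terminates because the groups are isomorphic.

A word of length $t$ defines a $t$-Lipschitz map. If $w$ is a product of $t$ conjugates of relators of $\cQ$ and their inverses, then $\|w(u)-1\|_2\leq tH_\cQ(u)^{1/2}$, and likewise for $\cP$. The inequalities follow.
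\end{proof}

Suppose that $\Lambda\subseteq\Z^4$ is finite and connected, and fix a spanning tree. The edges outside the tree and the boundaries of the plaquettes form a presentation $\cQ_\Lambda$ of the fundamental group of the $2$-complex made of the edges and plaquettes of $\Lambda$. By gauge invariance and invariance of Haar measure, we may set the variables on the tree equal to $1$ without changing $Z_N$ or any Wilson loop expectation. The Wilson measure then becomes
\begin{equation}\label{gauge}
Z_N^{-1}\exp\big(-\beta N^2H_{\cQ_\Lambda}(u)\big)\,du.
\end{equation}
Every word in the generators of $\cQ_\Lambda$ equals $U_\ell$ for a loop $\ell$, obtained by joining the corresponding edges along the tree.

\subsection{Nonlocal games}

A \textbf{POVM} is a finite family of positive matrices that sum to $1$. Suppose that we are given a POVM in $M_m(\C)$ for each question of a two-player game. We obtain an entangled strategy by letting the players share a maximally entangled state, with the first player using the POVMs and the second their transposes. The answers corresponding to POVM elements $B$ and $B'$ then occur with probability $\tr(BB')$. This is the only kind of strategy we need to construct.

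The games in \cite{MIP} have value at most $1/2$ when the machine does not halt, and have perfect finite-dimensional synchronous strategies when it does. Letting $R$ be the set of losing outcomes on question pairs that can be asked, we obtain the following statement.

\begin{fact}[MIP$^*$=RE]\label{mip}
From a Turing machine $T$, one can compute finite sets $I$ and $A$ and a set $R\subseteq(I\times A)^2$ with the following properties.
\begin{enumerate}
\item If $T$ halts, then for some $d$ there are projections $P_\xi\in M_d(\C)$, $\xi\in I\times A$, such that $\sum_aP_{(i,a)}=1$ for all $i$ and $P_\xi P_\zeta=0$ for all $(\xi,\zeta)\in R$.
\item If $T$ does not halt, then $\sum_{(\xi,\zeta)\in R}\tr(B_\xi B_\zeta)\geq1/2$ for all POVMs $(B_{(i,a)})_{a\in A}$, $i\in I$, in any matrix algebra.
\end{enumerate}
\end{fact}

Now consider a finite system of linear equations over $\mathbb F_2$. We write $v\in e$ if the variable $v$ occurs in the equation $e$, and we write $b_e$ for the right-hand side of $e$. In a \textbf{linear system game}, each player receives an equation or a single variable and assigns bits to the variables received. The players win if the equations they received are satisfied and their assignments agree on shared variables.

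The \textbf{solution group} \cite{CLS} has generators $J$ and $x_v$, one for each variable $v$. Its relators are
$$J^2,\qquad x_v^2,\qquad [J,x_v],\qquad [x_v,x_w]\quad(v,w\in e),\qquad J^{b_e}\prod_{v\in e}x_v.$$
An \textbf{operator solution} is a unitary representation of this group in which $J=-1$.

The next theorem was proved in the recent preprints \cite{LIN1,LIN2}. For the form used here, see \cite[Theorem 1 and Corollary 23]{LIN1}.

\begin{fact}[LIN-MIP$^*$=RE]\label{lin}
There is a rational $s<1$ such that, from a Turing machine $T$, one can compute a linear system game over $\mathbb F_2$ with the following properties.
\begin{enumerate}
\item If $T$ halts, then the system has a finite-dimensional operator solution.
\item If $T$ does not halt, then every finite-dimensional entangled strategy wins with probability at most $s$.
\end{enumerate}
\end{fact}

\section{The unitary case}

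\subsection{The group}

Throughout this section, fix a Turing machine $T$ and the linear system given by Fact \ref{lin}. Let $k$ be the number of generators of its solution group, including $J$, and set $r:=20k$. Let $\cP$ be the presentation obtained from that of the solution group by adding generators $y_1,\dots,y_r$ and relators
$$y_j^{-2}Jy_jJ\qquad(1\leq j\leq r).$$
Let $G$ be the group presented by $\cP$. We use the same letters for the generators and for the coordinates of a tuple $u$ of unitaries indexed by them.

We first show that, when $T$ does not halt, $J$ is close to $1$ in every approximate representation. Passing from approximate operator solutions to strategies is a standard step (see \cite{SV}), but we include the proof to keep track of the constants.

\begin{lemma}\label{nonhalt}
If $T$ does not halt, then $\|J-1\|_2^2\leq CH_\cP(u)$ for every tuple $u$ of unitaries of any size.
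\end{lemma}

\begin{proof}
Set $\epsilon:=H_\cP(u)^{1/2}$. For a unitary $w$, set $w':=\sgn(w+w^*)$. Functional calculus gives $\|w-w'\|_2\leq\|w^2-1\|_2$. Write $J'=1-2P$, where $P$ is a projection. Then
\begin{equation}\label{JP}
\|J-1\|_2\leq\epsilon+2(\tr P)^{1/2},
\end{equation}
so we may assume that $P\neq0$.

We have $\|[x_v',P]\|_2\leq C\epsilon$. Thus $h_v:=Px_v'P$ satisfies $\|x_vP-h_v\|_2\leq C\epsilon$ and $\|P-h_v^2\|_2\leq C\epsilon$. Let $X_v$ be the sign of $h_v$, computed in the corner $PM_N(\C)P$. Since $|t-\sgn t|\leq1-t^2$ on $[-1,1]$, we get $\|x_vP-X_v\|_2\leq C\epsilon$. Also $\|JP+P\|_2\leq\epsilon$.

For the rest of the proof, we work in the corner with its own normalized trace. The $X_v$ are self-adjoint unitaries there, and the preceding estimates give
$$\|X_vX_w-X_wX_v\|_2\leq\eta\quad(v,w\in e),\qquad \Big\|\prod_{v\in e}X_v-(-1)^{b_e}\Big\|_2\leq\eta,$$
where $\eta:=C\epsilon\,(N/\operatorname{rank}P)^{1/2}$.

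For a question with variables $v_1,\dots,v_t$ and an answer $a\in\{0,1\}^t$, set
$$D_a:=\prod_{i=1}^t\frac{1+(-1)^{a_i}X_{v_i}}2,\qquad B_a:=D_aD_a^*.$$
Summing over $a_t,\dots,a_1$ in turn shows that $(B_a)$ is a POVM. Moving $X_{v_i}$ to the $i$-th factor of $D_a$ gives
$$\|X_{v_i}B_a-(-1)^{a_i}B_a\|_2\leq C\eta.$$
If $a$ violates the equation that was asked, then applying this for all $i$ yields $\|B_a\|_2\leq C\eta$. Suppose next that two POVM elements $B$ and $B'$ correspond to answers that disagree at $v$. Then $\tr(BX_vB')$ is within $C\eta$ of both $\tr(BB')$ and $-\tr(BB')$, so $\tr(BB')\leq C\eta$.

The strategy therefore wins with probability at least $1-C\eta$. By Fact \ref{lin}(2), we have $\eta\geq1/C$. Thus $\operatorname{rank}P\leq C\epsilon^2N$, and \eqref{JP} finishes the proof.
\end{proof}

The next two lemmas count parameters. Approximate representations with $J$ near $1$ have at most $3kN^2$ of them. If $T$ halts, then genuine representations have at least $4kN^2$.

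\begin{lemma}\label{few}
Whether or not $T$ halts, for all $N$ and $0<\epsilon\leq1$, the set of tuples $u$ in $U(N)$ with
$$H_\cP(u)\leq\epsilon^2\quad\text{and}\quad\|J-1\|_2^2\leq1/40$$
is covered by at most $(C/\epsilon)^{3kN^2}$ sets of diameter at most $C\epsilon$.
\end{lemma}

\begin{proof}
Define $J'=1-2P$ as in the previous proof. Every eigenvalue of $J$ on the range of $P$ is at distance at least $\sqrt2$ from $1$. Hence $2\operatorname{rank}P\leq N/40$.

The relator for $y_j$ shows that $y_j$ is within $3\epsilon$ of the unitary $z_j:=y_j^{-1}J'y_jJ'$ in $\|\cdot\|_2$. Moreover,
$$z_j-1=2(P-y_j^{-1}Py_j)J'$$
has rank at most $m:=\lfloor N/40\rfloor$. We can thus write $z_j=1+2ab^*$, where $a$ and $b$ are $N\times m$ contractions.

The unit ball of a real normed space of dimension $2Nm$ has an $\epsilon$-net with at most $(3/\epsilon)^{2Nm}$ elements. Applying this to $a$ and $b$ in the operator norm, we find that $y_j$ lies in one of at most
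$$(3/\epsilon)^{4Nm}\leq(3/\epsilon)^{N^2/10}$$
fixed $\|\cdot\|_2$-balls of radius $7\epsilon$. Each of the other $k$ generators lies in one of at most $(2c/\epsilon)^{N^2}$ fixed balls of radius $\epsilon$. Since $k+r/10=3k$, the lemma follows.
\end{proof}

\begin{lemma}\label{many}
Suppose that $T$ halts. For all sufficiently large $N$ and all $0<\epsilon\leq1$, there is an $\epsilon$-separated set of $N$-dimensional zeros of $H_\cP$ with at least $C^{-N^2}\epsilon^{-4kN^2}$ elements.
\end{lemma}

\begin{proof}
Take an operator solution of some dimension $d$ and set $m:=d\lfloor N/2d\rfloor$. Assume that $N$ is large enough that $m^2\geq N^2/5$. By taking a direct sum, we obtain an operator solution $(X_v)$ on $\C^m$. Given $w_1,\dots,w_r\in U(m)$, define unitaries on $\C^m\oplus\C^m\oplus\C^{N-2m}$ by
$$J:=1\oplus(-1)\oplus1,\qquad x_v:=1\oplus X_v\oplus1,\qquad
y_j:=\frac12\begin{pmatrix}-1&-\sqrt3\,w_j^*\\ \sqrt3\,w_j&-1\end{pmatrix}\oplus1.$$
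The relators of the solution group hold on each summand. The displayed block is unitarily equivalent to $m$ copies of a rotation through $2\pi/3$, and $Jy_jJ=y_j^{-1}=y_j^2$. We thus have a zero of $H_\cP$.

Replacing $w_j$ by $\tilde w_j$ changes $y_j$ by $(3m/2N)^{1/2}\|w_j-\tilde w_j\|_2$, which is at least $\frac12\|w_j-\tilde w_j\|_2$. Let each $w_j$ range over a $2\epsilon$-separated subset of $U(m)$ with at least $(2c\epsilon)^{-m^2}$ elements. As $4kN^2\leq rm^2\leq5kN^2$, this gives the required number of zeros.
\end{proof}

The dimension $d$ is not bounded by any computable function of $T$. It affects how large $N$ must be in Lemma \ref{many}, but it does not affect $C$.

\subsection{The region}

Every finite $2$-complex is homotopy equivalent to a polyhedron in $\mathbb R^4$ (a theorem of Stallings; see \cite{DR}). We only need to control the fundamental group, but we need a region of the lattice and an effective construction.

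\begin{prop}\label{region}
From a finite presentation, one can compute a finite connected $\Lambda\subseteq\Z^4$ such that $\cQ_\Lambda$ presents the same group.
\end{prop}

\begin{proof}
Suppose that there are $n$ generators. Let $Y\subseteq\mathbb R^2$ be the graph consisting of the lattice edges in $[0,n]\times[0,1]$ together with the edge from $o:=(-1,0)$ to $(0,0)$. Identify the generators with a basis of the free group $\pi_1(Y,o)$. Each relator is represented by a closed walk $o=p_0,p_1,\dots,p_t=o$ with $t\geq2$ that visits $o$ only at its ends.

Given an integer $a$, we lift this walk to a lattice loop in $Y\times[a,a+t-1]$. Traverse the edge $p_{i-1}p_i$ at height $a+i-1$, and climb one unit after each edge other than the last. Then descend along $\{o\}\times[a,a+t-1]$. The lift is a simple closed curve.

Carry this out for all the relators, using pairwise disjoint intervals $I_j\subseteq[0,L]$ for some integer $L$. Call the resulting curves $\gamma_j$. The curve $\gamma_j$ lies in the solid box $B_j:=[-1,n]\times[0,1]\times I_j$. In $\mathbb R^4$, set
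$$X_0:=Y\times[0,L]\times\{0\},\qquad X_j:=(\gamma_j\times[0,1])\cup(B_j\times\{1\})\quad(j\geq1),$$
and let $X$ be the union of these sets. For $j\geq1$, the sets $X_j$ are contractible and pairwise disjoint, and $X_j\cap X_0=\gamma_j\times\{0\}$. By van Kampen's theorem, $\pi_1(X)$ is the given group.

The set $X$ is a union of cells of the unit cubical lattice. Set $\Lambda:=2X\cap\Z^4$. We claim that any unit cell $\sigma$ with all its vertices in $\Lambda$ is contained in $2X$. Indeed, one vertex of $\sigma$ has odd coordinates in all the directions in which $\sigma$ extends. That vertex is the center of the smallest cell of the doubled lattice containing $\sigma$. Since $2X$ is a union of doubled cells and contains this center, it contains that cell.

The edges and plaquettes of $\Lambda$ therefore form the $2$-skeleton of $2X$ in its subdivision into unit cells. Hence $\cQ_\Lambda$ presents $\pi_1(X)$.
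\end{proof}

\subsection{The Wilson measure}

Apply Proposition \ref{region} to $\cP$ to obtain $\Lambda$. Write $H:=H_{\cQ_\Lambda}$, and let $g$ be the number of generators of $\cQ_\Lambda$. Let $\Phi$ and $\Psi$ be given by Lemma \ref{change}. The $J$-coordinate of $\Phi$ is a word in the generators of $\cQ_\Lambda$, so it has the form $U_\ell$ for a loop $\ell$ that we can compute. Set
$$\cE:=\{u\in U(N)^g:\|U_\ell-1\|_2^2\leq1/40\},\qquad Z_N^\cE:=\int_\cE e^{-\beta N^2H(u)}\,du.$$

\begin{prop}\label{estimates}
Let $\beta\geq1$ be an integer and set $\lambda:=\frac12\log\beta$.
\begin{enumerate}
\item For all $N$, we have $F_N(\Lambda,\beta)\geq-g\lambda-C$.
\item If $T$ halts, then $F_N(\Lambda,\beta)\geq(4k-g)\lambda-C$ for all sufficiently large $N$.
\item For all $N$, we have $N^{-2}\log Z_N^\cE\leq(3k-g)\lambda+C$.
\item If $T$ does not halt, then $H(u)\geq1/C$ whenever $\|U_\ell-1\|_2^2>10^{-3}$.
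\end{enumerate}
\end{prop}

\begin{proof}
For (1) and (2), set $\epsilon:=\beta^{-1/2}$, and let $\Sigma$ be an $\epsilon$-separated set of zeros of $H_\cP$. The map $\Psi$ sends these to zeros of $H$, and $\Phi\Psi$ fixes them. Since $\Phi$ is Lipschitz, the balls of radius $\epsilon/C$ around the points of $\Psi(\Sigma)$ are pairwise disjoint for a suitable $C$. On each of these balls, we have $H\leq C\epsilon^2=C/\beta$. By \eqref{gauge} and Fact \ref{volume},
$$Z_N\geq|\Sigma|\,(\epsilon/C)^{gN^2}e^{-CN^2}.$$
Taking $\Sigma$ to consist of the trivial representation gives (1). Taking the set from Lemma \ref{many} gives (2).

For (3), let $0<\epsilon\leq1$ and set $\cE_\epsilon:=\{u\in\cE:H(u)\leq\epsilon^2\}$. On $\Phi(\cE_\epsilon)$ we have $H_\cP\leq(C\epsilon)^2$ and $\|J-1\|_2^2\leq1/40$. Thus $\Phi(\cE_\epsilon)$ is covered by at most $(C/\epsilon)^{3kN^2}$ sets of diameter at most $C\epsilon$. This follows from Lemma \ref{few} when $C\epsilon\leq1$, and a single set suffices otherwise.

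For $u,u'\in\cE_\epsilon$, Lemma \ref{change} gives
$$\dist(u,u')\leq\dist(\Psi\Phi u,\Psi\Phi u')+C\epsilon\leq C\dist(\Phi u,\Phi u')+C\epsilon.$$
The preimages in $\cE_\epsilon$ of the covering sets therefore have diameter at most $C\epsilon$. By Fact \ref{volume}, the Haar measure of $\cE_\epsilon$ is at most $C^{N^2}\epsilon^{(g-3k)N^2}$.

Now split $\cE$ into the sets on which $(j-1)/\beta\leq H\leq j/\beta$, for $1\leq j\leq\beta$, and the set on which $H>1$. We obtain
$$Z_N^\cE\leq C^{N^2}e^{(3k-g)\lambda N^2}\sum_{j=1}^\beta\big(e^{1-j}j^{g/2}\big)^{N^2}+e^{-\beta N^2}.$$
The sum is at most $\big(\sum_{j\geq1}e^{1-j}j^{g/2}\big)^{N^2}\leq C^{N^2}$. Also $e^{-\beta}\leq Ce^{-g\lambda}$. This proves (3).

Finally, if $T$ does not halt, then Lemma \ref{nonhalt} gives $\|U_\ell-1\|_2^2\leq CH_\cP(\Phi u)\leq CH(u)$, which proves (4).
\end{proof}

\begin{thm}\label{gaugethm}
From a Turing machine $T$ and an integer $K\geq1$, one can compute a finite connected $\Lambda\subseteq\Z^4$, a loop $\ell$ in $\Lambda$, an integer $\beta\geq1$, and a rational number $q$ with the following properties.
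\begin{enumerate}
\item If $T$ halts, then for all sufficiently large $N$,
$$F_N(\Lambda,\beta)\geq q+K\quad\text{and}\quad W_N(\Lambda,\beta,\ell)\leq0.99.$$
\item If $T$ does not halt, then for all $N$,
$$F_N(\Lambda,\beta)\leq q-K\quad\text{and}\quad W_N(\Lambda,\beta,\ell)\geq0.999.$$
\end{enumerate}
\end{thm}

\begin{proof}
Take $\Lambda$ and $\ell$ as above, and fix one value of $C$ that works in all parts of Proposition \ref{estimates}. Compute an integer $\beta$ for which $\lambda=\frac12\log\beta$ satisfies
$$k\lambda/2>K+C+2\quad\text{and}\quad\beta/C>g\lambda+C+10.$$
Let $q$ be a rational number within $1$ of $(7k/2-g)\lambda$.

Suppose that $T$ halts. For large $N$, part (2) of the proposition gives
$$F_N\geq q-1+k\lambda/2-C\geq q+K.$$
By parts (2) and (3), the Wilson measure of $\cE$ is at most $e^{-(k\lambda-2C)N^2}$, which tends to $0$. Outside $\cE$ we have $\re\tr U_\ell<79/80$. Hence $\limsup_NW_N\leq79/80<0.99$.

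Suppose that $T$ does not halt. By parts (1) and (4), the set on which $\|U_\ell-1\|_2^2>10^{-3}$ has Wilson measure at most
$$\exp\big((g\lambda+C-\beta/C)N^2\big)\leq e^{-10}<10^{-4}.$$
It follows that $W_N\geq1-\frac12\cdot10^{-3}-2\cdot10^{-4}>0.999$. It also follows that $Z_N\leq2Z_N^\cE$. Part (3) now gives
\[
F_N\leq(3k-g)\lambda+C+1\leq q-k\lambda/2+C+2\leq q-K.\qedhere
\]
\end{proof}

The first theorem of the introduction follows. An approximation of the free energy with error less than $K$ would decide whether $T$ halts, by comparison with $q$. An approximation of the Wilson loop expectation to within $1/250$ would do the same, by comparison with $0.9945$.

The construction works in $\Z^d$ for every $d\geq4$, since $\Z^4\subseteq\Z^d$. In $\Z^2$, the plaquette variables are independent, so the free energy is given by the one-plaquette solution of \cite{GW}. This leaves one dimension open.

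\begin{question}
Can the large $N$ limit of $F_N(\Lambda,\beta)$ be approximated by an algorithm for finite $\Lambda\subseteq\Z^3$?
\end{question}

Our proof also depends on the topology of the region, which suggests the following.

\begin{question}
Can the large $N$ limit of $F_N(\Lambda,\beta)$ be approximated by an algorithm when $\Lambda$ is a box in $\Z^4$?
\end{question}

\section{The Hermitian case}

\subsection{Potentials in two matrices}

By a \textbf{confining potential} we mean a self-adjoint polynomial $V$ with rational coefficients, in two noncommuting self-adjoint variables $x$ and $y$, whose part of highest degree is a positive multiple of $x^{2M}+y^{2M}$ for some $M\geq1$. By H\"older's inequality, $\tr V(X,Y)$ is then bounded below, uniformly over Hermitian matrices $X$ and $Y$ of all sizes.

We begin with a zero temperature statement in the spirit of \cite{GH}. The additional points are that there are only two matrices and that their norms are unrestricted.

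\begin{prop}\label{potential}
From a Turing machine $T$, one can compute a confining potential $V$ with the following properties.
\begin{enumerate}
\item If $T$ halts, then $\tr V(X,Y)<-1$ for some Hermitian contractions $X$ and $Y$.
\item If $T$ does not halt, then $\tr V(X,Y)\geq1$ for all Hermitian matrices $X$ and $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $I$, $A$ and $R$ be as in Fact \ref{mip}, and set $n:=|I|$. Choose distinct rationals $t_\xi\in[-1,1]$ for $\xi\in I\times A$. Let $f_\xi$ be the square of the Lagrange polynomial that equals $1$ at $t_\xi$ and $0$ at the other chosen points. Define
\begin{align*}
b_\xi&:=n\,yf_\xi(x)y,\\
L&:=\frac12\sum_{(\xi,\zeta)\in R}(b_\xi b_\zeta+b_\zeta b_\xi),\\
D&:=(y^2-y)^2+\sum_{i\in I}\Big(y-\sum_{a\in A}b_{(i,a)}\Big)^2.
\end{align*}
When evaluated at Hermitian matrices, $D$ and the $b_\xi$ are positive, and $\tr L\geq0$.

Suppose first that $T$ halts, and take the projections $P_\xi\in M_d(\C)$ from Fact \ref{mip}(1). Let $\pi$ be the projection of $\C^I$ onto the constant vectors, and let $e_i$ be the projection onto the $i$-th coordinate. On $\C^I\otimes\C^d$, set
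$$X:=\sum_{i,a}t_{(i,a)}\,e_i\otimes P_{(i,a)},\qquad Y:=\pi\otimes1.$$
These are Hermitian contractions. Since $n\pi e_i\pi=\pi$, we have $b_\xi=\pi\otimes P_\xi$. Therefore
\begin{equation}\label{honest}
L=D=0\quad\text{and}\quad\tr Y=1/n.
\end{equation}

Suppose next that $T$ does not halt and that $\|X\|,\|Y\|\leq2$. Set $\eta:=(\tr D)^{1/2}$. We claim that
\begin{equation}\label{sound}
\tr L\geq\tfrac12\tr Y-C\eta.
\end{equation}
Let $Q$ be the spectral projection of $Y$ for $[1/2,\infty)$. Then $\|Y-Q\|_2\leq2\|Y^2-Y\|_2\leq2\eta$. This proves the claim if $Q=0$, so assume that $Q\neq0$.

We have $\|b_\xi-Qb_\xi Q\|_2\leq C\eta$. Thus the positive matrices $S_i:=\sum_aQb_{(i,a)}Q$ satisfy $\|S_i-Q\|_2\leq C\eta$. In the corner determined by $Q$, set $S_i':=\max(S_i,1)^{-1/2}$. Then $\|S_i'-Q\|_2\leq\|S_i-Q\|_2$. For fixed $i$, the positive matrices $S_i'b_{(i,a)}S_i'$ sum to $\min(S_i,1)$. Adding $(Q-S_i)_+$ to one of them produces a POVM $(B_{(i,a)})_a$ in the corner, and $\|B_\xi-b_\xi\|_2\leq C\eta$ for all $\xi$. By Fact \ref{mip}(2),
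$$\tr L\geq\sum_{(\xi,\zeta)\in R}\tr(B_\xi B_\zeta)-C\eta\geq\tfrac12\tr Q-C\eta,$$
which proves \eqref{sound}.

Set $V_0:=8nL-4ny+\kappa D$, where $\kappa$ is a positive integer. At the pair in \eqref{honest}, we have $\tr V_0=-4$. In the situation of \eqref{sound}, we have $\tr V_0\geq\kappa\eta^2-C\eta$. Choose $\kappa$ so that this is at least $-1/2$ for all $\eta$.

It remains to remove the bound on the norms. Let $m$ be the degree of $V_0$. Given arbitrary Hermitian $X$ and $Y$, let $\tilde X$ and $\tilde Y$ be obtained by truncating their eigenvalues to $[-2,2]$. Define $\rho\geq0$ by
$$\rho^m=\tr|X-\tilde X|^m+\tr|Y-\tilde Y|^m.$$
Expanding $V_0$ around $(\tilde X,\tilde Y)$ and applying H\"older's inequality, we obtain
$$|\tr V_0(X,Y)-\tr V_0(\tilde X,\tilde Y)|\leq C\sum_{j=1}^m\rho^j\leq\frac12+C\rho^m.$$
For real $t$ and $2M>m$, the binomial theorem gives
$$(t/2)^{2M}\geq\binom{2M}{m}2^{-m}(|t|-2)_+^m.$$
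We can therefore compute $M$, with $2M>m$, such that $V_1:=(x/2)^{2M}+(y/2)^{2M}$ always satisfies $\tr V_1\geq C\rho^m$.

Set $V:=V_0+V_1+2$, a confining potential. If $T$ does not halt, then $\tr V\geq-\frac12-\frac12+2=1$ everywhere. If $T$ halts, then $\tr V\leq-4+\frac12+2<-1$ at the pair in \eqref{honest}.
\end{proof}

\subsection{Free energy and ground state energy}

Equip the pairs of Hermitian $N\times N$ matrices with the Euclidean norm $\Tr(X^2+Y^2)^{1/2}$, where $\Tr=N\tr$. Let $\gamma_N$ be the centered Gaussian measure for which each of the $2N^2$ orthonormal coordinates has variance $1/N$. This is the law of two independent GUE matrices.

For a confining potential $V$, the \textbf{free energy} and the \textbf{ground state energy} are
\begin{align*}
F_N(V)&:=N^{-2}\log\int e^{-N^2\tr V}\,d\gamma_N,\\
E_N(V)&:=\inf_\psi\int\big(N^{-3}|\nabla\psi|^2+(\tr V)|\psi|^2\big)\,dX\,dY.
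\end{align*}
Here $\psi$ ranges over Schwartz functions of $L^2$-norm $1$. Thus $N^2E_N(V)$ is the bottom of the spectrum of the usual Hamiltonian $-N^{-1}\Delta+N\Tr V$.

\begin{thm}\label{matrixthm}
From a Turing machine $T$ and an integer $K\geq1$, one can compute a confining potential $V$ with the following properties.
\begin{enumerate}
\item If $T$ halts, then $F_N(V)\geq K$ and $E_N(V)\leq-K$ for all sufficiently large $N$.
\item If $T$ does not halt, then $F_N(V)\leq-K$ and $E_N(V)\geq K$ for all $N$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $V$ be given by Proposition \ref{potential}. We show that $\beta V$ works for a computable integer $\beta\geq K$. If $T$ does not halt, then $F_N(\beta V)\leq-\beta$ and $E_N(\beta V)\geq\beta$ directly from the definitions.

Suppose that $T$ halts. Take direct sums of the pair from Proposition \ref{potential}(1) and pad with a zero block of bounded size. For every large $N$, this gives $N\times N$ Hermitian contractions $X_0$ and $Y_0$ with $\tr V(X_0,Y_0)\leq-1$.

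For $0<\epsilon\leq1$, let $\nu$ be the law of $(X_0+\epsilon G_1,Y_0+\epsilon G_2)$, where $(G_1,G_2)$ has law $\gamma_N$. Wick's formula gives $\mathbb E\tr G_i^{2j}\leq(2j-1)!!$. By H\"older's inequality, it follows that $\int\tr V\,d\nu\leq-1+C\epsilon$. We can thus compute a rational $\epsilon$, independent of $N$, for which this integral is at most $-1/2$.

The relative entropy of $\nu$ with respect to $\gamma_N$ is
$$N^2\Big(2\log(1/\epsilon)+\epsilon^2-1+\tfrac12\tr(X_0^2+Y_0^2)\Big)\leq N^2\big(2\log(1/\epsilon)+1\big).$$
Jensen's inequality now gives
$$F_N(\beta V)\geq\beta/2-2\log(1/\epsilon)-1.$$

Let $\psi$ be the square root of the Lebesgue density of $\nu$. Each of the $2N^2$ coordinates contributes $N/4\epsilon^2$ to $\int|\nabla\psi|^2$. Hence
$$E_N(\beta V)\leq\frac1{2\epsilon^2}-\frac\beta2.$$
Since $\epsilon$ has been computed, we can compute $\beta$ so that both inequalities in (1) hold.
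\end{proof}

The second theorem of the introduction follows, since an approximation of either quantity with error less than $K$ would decide whether $T$ halts.

\section{Applications to the bootstrap and to finite $N$}

At each level of the bootstrap, one minimizes a moment or an energy subject to finitely many polynomial equations and inequalities that the limiting moments are known to satisfy. These may include the loop equations, positivity and large $N$ factorization. By Tarski's theorem, the rational lower bounds obtained at the various levels can be effectively listed. This is the only feature of the method that we use.

Accordingly, a \textbf{lower bound scheme} for a quantity $a_N$ is an algorithm which, on each input, lists rational numbers that are all at most $\limsup_Na_N$. We place no restriction on how these numbers are found.

\begin{cor}\label{bootstrap}
\
\begin{enumerate}
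\item For every lower bound scheme for Wilson loop expectations on finite regions of $\Z^4$, there is an input $(\Lambda,\beta,\ell)$ such that $W_N(\Lambda,\beta,\ell)\geq0.999$ for all $N$, while every listed bound is at most $0.99$.
\item For every lower bound scheme for two-matrix ground state energies and every integer $K\geq1$, there is a confining potential $V$ such that $E_N(V)\geq K$ for all $N$, while every listed bound is at most $-K$.
\end{enumerate}
\end{cor}

\begin{proof}
Given $T$, run the scheme in (1) on the input supplied by Theorem \ref{gaugethm} with $K=1$. If it ever lists a number greater than $0.99$, then $T$ does not halt. The set of machines that do not halt is not computably enumerable. So for some such machine, no number greater than $0.99$ is ever listed, and this proves (1). The proof of (2) is the same, using Theorem \ref{matrixthm}.
\end{proof}

For each fixed $N$, the number $W_N(\Lambda,\beta,\ell)$ is a ratio of integrals of explicit Lipschitz functions over a compact Lie group. It can therefore be computed to any precision, and one might try to obtain the limit by extrapolation. Our last result shows how badly this can fail.

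\begin{cor}
For every computable function $f$ from inputs to positive integers, there is an input $(\Lambda,\beta,\ell)$ with $\Lambda\subseteq\Z^4$ such that $W_N(\Lambda,\beta,\ell)>0.998$ for all $N\leq f(\Lambda,\beta,\ell)$, whereas $W_N(\Lambda,\beta,\ell)\leq0.99$ for all sufficiently large $N$.
\end{cor}

\begin{proof}
Given $T$, form the input from Theorem \ref{gaugethm} with $K=1$. Compute $W_N$ to within $10^{-4}$ for each $N\leq f(\Lambda,\beta,\ell)$. Declare that $T$ halts if and only if one of the computed values is less than $0.9985$.

By Theorem \ref{gaugethm}(2), the declaration is correct for every machine that does not halt. It must therefore be wrong for some machine that halts. The input associated with that machine has both of the stated properties.
\end{proof}

\end{document}
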